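\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\cE}{\mathcal E_0}
\newcommand{\cW}{\mathcal W}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fk}{\mathfrak k}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Finite volume quotients of Lipschitz domains]{Finite volume quotients of bounded domains with Lipschitz boundary}
\author{Claude}
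\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a bounded pseudoconvex domain with Lipschitz boundary is
biholomorphic to a bounded symmetric domain as soon as it covers a
manifold of finite K\"ahler--Einstein volume. Every bounded symmetric
domain occurs. This extends the theorem of Pu and Wang for piecewise
$C^2$ boundaries. No convexity, boundary smoothness, curvature bound or
squeezing estimate is assumed. The main step turns a sector of
semicomplete holomorphic vector fields into a complete one, by showing
that certain Monge--Amp\`ere measures cannot escape to infinity in the
quotient.
\end{abstract}

\maketitle

\section{Introduction}

A bounded domain in $\C^n$ with many automorphisms and a reasonably
regular boundary is expected to be one of a few models. By the theorem of
Wong and Rosay \cite{W77,R79}, the ball is the only domain with $C^2$
boundary that covers a compact manifold, and Zimmer \cite{Zc} lowered the
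regularity to $C^{1,1}$. When corners are allowed, products of balls
appear, as in the work of Pinchuk \cite{P82} on homogeneous domains and of
Kodama \cite{K86} on compact quotients. A domain with a compact quotient
is symmetric if it is convex, by Frankel \cite{F89}, or semialgebraic, by
the recent preprint \cite{OAI}.

For quotients of finite volume, Zimmer \cite{Zf} characterized the ball
among pseudoconvex domains with $C^2$ boundary, and Kuai--Liu--Wu
\cite{KLW} proved symmetry for convex domains. Pu and Wang, after treating
a two-dimensional convex case in \cite{PW1}, showed in
\cite[Theorem 1.1]{PW2} that a bounded pseudoconvex domain with piecewise
$C^2$ boundary and a quotient of finite K\"ahler--Einstein volume is a
product of balls. In all these finite volume results the boundary is
Lipschitz, that is, the domain is locally the region above a Lipschitz
graph. Our main result is that this alone forces symmetry.

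\begin{thm}\label{main}
Let $D\subset\C^n$, $n\ge2$, be a bounded pseudoconvex domain with
Lipschitz boundary. Suppose that a discrete group $\Gamma\le\Aut(D)$ acts
freely and that $\Gamma\backslash D$ has finite K\"ahler--Einstein volume.
Then $D$ is biholomorphic to a bounded symmetric domain.
\end{thm}

A Lipschitz boundary has no local model to rescale to. What it does
provide is a cone of inward translations, and we exploit it through the
next theorem. A holomorphic vector field is \emph{semicomplete} if its
flow exists for all $t\ge0$. We call a nonzero field $X$ \emph{sectorial}
if $\zeta X$ is semicomplete for all $\zeta$ in some open sector of $\C$.

\begin{thm}\label{field}
Let $D\subset\C^n$, $n\ge2$, be a bounded domain carrying a
plurisubharmonic function $\rho$ with
\begin{equation}\label{index}
0<-\rho\le C\operatorname{dist}(\cdot,\partial D)^\eta
\end{equation}
for some $C,\eta>0$, and let $\Gamma$ be as in Theorem~\ref{main}. For
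every sectorial field $X$ there are $c_j\in\C$ and $\gamma_j\in\Gamma$
such that $c_j\gamma_j^*X$ converges locally uniformly to a nonzero
complete vector field $Y$. Moreover, $iY$ has negative divergence for the
K\"ahler--Einstein volume.
\end{thm}

\begin{rmk}
The conclusion of Theorem~\ref{main} is optimal, because every bounded
symmetric domain has a bounded convex realization and a compact quotient
\cite{Bo63}. A piecewise $C^1$ boundary with transversal faces is
Lipschitz. For piecewise $C^2$ boundaries, Theorem~\ref{main} and
Pinchuk's theorem \cite{P82} give back the product of balls in
\cite[Theorem 1.1]{PW2}. We do not settle the case of a merely continuous
boundary: the Lipschitz condition is used both for \eqref{index} and for
the sector.
\end{rmk}

The volume hypothesis follows from two other natural ones.

\begin{cor}\label{cor}
Let $D\subset\C^n$, $n\ge2$, be a bounded pseudoconvex domain with
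Lipschitz boundary on which a discrete group $\Gamma\le\Aut(D)$ acts
freely. If $\Gamma\backslash D$ has finite Kobayashi--Eisenman volume, or
is quasi-projective, then $D$ is biholomorphic to a bounded symmetric
domain.
\end{cor}

Section~\ref{sec2} collects the tools and splits a symmetric factor off
$D$. The theorems are proved in Section~\ref{sec3}. There we show that the
level sets of a plurisubharmonic extremal function carry measures which
stay in a fixed compact part of $\Gamma\backslash D$. We then choose the
function so that an edge of the sector almost preserves volume on most of
these measures.

\section{Preliminaries}\label{sec2}

\subsection{Notations}
\begin{enumerate}
\item $D$, $\rho$ and $\Gamma$ are as in Theorem~\ref{field}, and
$M=\Gamma\backslash D$. We assume $D\subset\B^n$ and put
$d_D=\operatorname{dist}(\cdot,\partial D)$. The domain $D$ is
hyperconvex, hence pseudoconvex and taut \cite{KR81}.
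\item PSH means plurisubharmonic, $dd^c=i\partial\bar\partial$ and
$\MA(w)=(dd^cw)^n$. The standard mollification of $w$ at scale $e$ is
$w^e$.
\item For a bounded pseudoconvex open set $G$, let $dd^c\varphi_G$ be the
complete K\"ahler--Einstein metric \cite{CY80,MY83}, with
$\det((\varphi_G)_{j\bar k})=\exp\varphi_G$. We put $\varphi=\varphi_D$,
$\omega=dd^c\varphi$ and
$\Delta=\sum\varphi^{j\bar k}\partial_j\partial_{\bar k}$. Volumes are
computed with $\omega^n$.
\item $C$ and $c$ are positive constants that may change from line to line.
\end{enumerate}

\subsection{Pluripotential theory}
Let $\cE$ be the class of bounded negative PSH functions on $D$ with zero
boundary values and finite Monge--Amp\`ere mass. For a Borel set $E$, let
$\cp E$ be the supremum of $\MA(w)(E)$ over PSH functions $-1\le w\le0$ on
$D$. Pulling back test functions shows that injective holomorphic
self-maps of $D$ do not increase capacity. We use the following standard
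facts about locally bounded PSH functions \cite{BT82,BT87,Ce04,Di09,GZ17}.
\begin{enumerate}
\item[(P1)] The operator $\MA$ is local in the plurifine topology. If
$w_1\le w_2$, then $\MA(w_1)\le\MA(w_2)$ on $\{w_1=w_2\}$. If
$w_j\downarrow w$ and $O$ is a plurifine open Borel set, then
$\liminf\MA(w_j)(O)\ge\MA(w)(O)$.
\item[(P2)] Integration by parts is valid in $\cE$. If $w_1\in\cE$ and
$w_1\le w_2<0$, then $w_2\in\cE$ and $\int\MA(w_2)\le\int\MA(w_1)$. For
$w_1\in\cE$, $w_2\in\cE\cup\{0\}$ and $a>0$,
\[
a^n\cp\{w_1<w_2-2a\}\le\MA(w_1)\{w_1<w_2-a\}.
\]
\item[(P3)] If $\MA(w_i)\ge f_i\omega^n$ for $i=1,2$, then
$dd^cw_1\wedge(dd^cw_2)^{n-1}\ge f_1^{1/n}f_2^{1-1/n}\omega^n$.
\end{enumerate}

Part (1) of the next lemma is a local form of the invariance behind the
Futaki--Morita integrals \cite{FM85}. Vector fields act as derivations of
type $(1,0)$.

\begin{lemma}\label{futaki}
Let $Y$ be a holomorphic vector field on $D$.
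\begin{enumerate}
\item Let $w_0,w_1$ be smooth near the closure of an open set
$D_0\Subset D$ and equal near $\partial D_0$. If $\Real Yw_i>-1$ on
$\overline{D_0}$, then
\[
\int_{D_0}\frac{\MA(w_0)}{1+Yw_0}=\int_{D_0}\frac{\MA(w_1)}{1+Yw_1}.
\]
\item If $w$ is bounded and PSH, then $Y(w^e)-(Yw)^e\to0$ locally
uniformly as $e\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $h=w_1-w_0$, $w=w_0+th$ and $\phi(x)=1/(1+x)$. Let $a^{j\bar k}$
be the cofactor matrix of $(w_{j\bar k})$, which is divergence free. The
$t$-derivative of $\int\phi(Yw)\det(w_{j\bar k})$ is
\[
\int\phi'(Yw)\,Yh\,\det(w_{j\bar k})+\int\phi(Yw)\sum a^{j\bar k}h_{j\bar k}.
\]
Integrate the second term by parts in $\bar z_k$. Since
$(Yw)_{\bar k}=\sum Y^lw_{l\bar k}$, it cancels the first.

(2) At $z$, the difference is the integral of $w$ against a kernel of size
$O(e^{-2n})$ and mean zero, supported in $B(z,e)$. By the submean
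inequality on balls of radius $3e/2$ centered in $B(z,e/2)$, its modulus
is at most $C(\sup_{B(z,2e)}w-\sup_{B(z,e/2)}w)$. This is
$O(1/|\log e|)$, because $\sup_{B(z,r)}w$ is bounded and convex in
$\log r$.
\end{proof}

\subsection{K\"ahler--Einstein potentials}
The function $\varphi_G$ is the decreasing limit of the potentials of a
smooth strongly pseudoconvex exhaustion of $G$, and these blow up at the
boundary. By the comparison principle, $\varphi_G$ therefore dominates
every locally bounded PSH subsolution of its equation. In particular it
increases when $G$ shrinks. Comparison with balls gives
\begin{equation}\label{growth}
0\le\varphi\le C_0\log(1/|\rho|)+C,\qquad C_0=2n/\eta.
\end{equation}
We need the following theorem of Tsuji and Choi.

\begin{thm}[{\cite[Theorem 3.2]{Ts13}, \cite{Ch15}}]\label{variation}
Let $\mathcal G\subset\C^n\times\C$ be a bounded pseudoconvex domain with
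slices $\mathcal G_a\subset\C^n$. Then
$(z,a)\mapsto\varphi_{\mathcal G_a}(z)$ is PSH on $\mathcal G$.
\end{thm}

\subsection{Semicomplete vector fields}
For a holomorphic vector field $X$ on $D$, set
\[
f_X=\sum\partial_jX^j+X\varphi,\qquad u_X=-\Real f_X.
\]
Then $\partial_{\bar k}f_X=\sum X^j\varphi_{j\bar k}$ and
$\Delta f_X=f_X$. The flow $\Phi_t$ of $X$ satisfies
\begin{equation}\label{jac}
J_t:=\frac{\Phi_t^*\omega^n}{\omega^n}
=\exp\Big(-2\int_0^tu_X\circ\Phi_{t'}\,dt'\Big).
\end{equation}
If $X$ is semicomplete, then $\Phi_t$ is injective and
$\varphi_{\Phi_t(D)}\ge\varphi$, so $J_t\le1$ and $u_X\ge0$. If $u_X=0$,
the local flow preserves $\omega^n$, hence $\omega$, so $X$ is complete.
By the Cheng--Yau estimate \cite{CY75}, a nonzero solution $u\ge0$ of
$\Delta u=u$ is positive and
\begin{equation}\label{harnack}
|\nabla\log u|_\omega\le C(n).
\end{equation}

\begin{lemma}\label{limit}
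\begin{enumerate}
\item Let $Y_j$ be holomorphic vector fields on $D$, uniformly bounded on
some ball. Suppose that the trajectories starting in any given compact set
exist for $0\le t\le1$ when $j$ is large. Then a subsequence converges
locally uniformly to a semicomplete field.
\item If $G_t$, $t\ge0$, is a smooth family of holomorphic self-maps of
$D$ with $G_0=\mathrm{id}$, then $\partial_tG_t|_{t=0}$ is semicomplete.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume that $Y_j$ converges on the ball. Then the flows
$\Phi^j_t$ converge on a smaller ball for $0\le t\le t_0$. By Vitali's
theorem and tautness, they converge locally uniformly on
$[0,t_0]\times D$ to self-maps of $D$. We have
\[
\Phi_t^j(z)-z=\Big(\int_0^td\Phi^j_{t'}(z)\,dt'\Big)Y_j(z).
\]
On a given compact set, the matrix has an invertible limit if $t>0$ is
small. So $Y_j$ converges on $D$, and the flow of the limit exists
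everywhere up to time $t_0$, hence forever.

(2) For small $t$, the $j$-th iterate of $G_{t/j}$ converges on a ball to
the time $t$ flow. Apply Vitali's theorem and tautness again.
\end{proof}

Let $\delta_X(z)\in(0,\infty]$ be the radius of the largest disc about $0$
on which the complex integral curve through $z$ is a holomorphic map into
$D$. It is lower semicontinuous in $(X,z)$. If $X\ne0$, then
$-\log\delta_X$ is PSH. Indeed, let $\phi$ be a closed analytic disc in
$D$ and $\lambda$ a holomorphic function with
$|\lambda|<\delta_X\circ\phi$ on the boundary circle. The map
$(a,\zeta)\mapsto\Phi_{\zeta\lambda(a)}(\phi(a))$ is defined on a Hartogs
figure. Since $D$ is Stein, it extends to a map of the bidisc into $D$,
and $|\lambda|\le\delta_X\circ\phi$ on the whole disc.

For $0<\alpha\le\pi/4$ we write
\[
S=\{0\le\arg\zeta\le2\alpha\}\cup\{0\},\qquad\xi=\exp(i\alpha),\qquad
\kappa=\sin\alpha.
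\]
Suppose that $X\ne0$ and that $\zeta X$ is semicomplete for $\zeta\in S$.
Then $(\Phi_\zeta)_{\zeta\in S}$ is a commutative semigroup of injective
self-maps, and the integral curve through $z$ is defined on the convex set
$S+\{|\zeta|<\delta_X(z)\}$. With $\delta=\delta_X$, $\zeta\in S$ and
$r>0$, we get
\begin{equation}\label{delta}
\delta\circ\Phi_\zeta\ge\delta,\qquad
\delta+\kappa r\le\delta\circ\Phi_{r\xi}\le\delta+r,\qquad
\{\delta>r\}\subset\Phi_{r\xi}(D).
\end{equation}
The function $f_X$ is a linear combination of the nonnegative functions
$u_X$ and $u_{\xi^2X}$, whose sum is $2\cos\alpha\,u_{\xi X}$. So
\eqref{harnack} and the completeness of $\omega$ give
\begin{equation}\label{size}
u_{\xi X}>0,\qquad|X|_\omega\le Cu_{\xi X},\qquad
\delta_Xu_{\xi X}\ge c,
\end{equation}
with constants depending only on $n$ and $\alpha$.

\subsection{A Monge--Amp\`ere inequality on the quotient}
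Since $M$ is complete and has finite volume, it has cutoff functions
$\chi\uparrow1$ with $\sup|\nabla\chi|\to0$, and its bounded subharmonic
functions are constant (see \cite[Lemma 2.5]{PW2}, whose proof applies).
The following lemma is the only use of finite volume in
Theorem~\ref{field}.

\begin{lemma}\label{CY}
For every $\Lambda>1$ there are a compact set $K\subset D$, a continuous
function $F\ge1/4$ equal to $\Lambda$ outside $\Gamma K$, and a PSH
function $\psi\le\varphi$ on $D$, $\psi\not\equiv-\infty$, such that
\begin{equation}\label{detpsi}
\det(\psi^e_{j\bar k})^{1/n}\ge\big((F\exp\varphi)^{1/n}\big)^e
\qquad(e>0).
\end{equation}
\end{lemma}
\begin{proof}
We work on $M$ and write $\omega_\sigma=\omega+dd^c\sigma$. First we show
that $\int\omega_\sigma^k\wedge\omega^{n-k}=\Vol M$ for every bounded
$\omega$-PSH function $\sigma$. Assume this for some $k<n$, take
$\sigma\ge0$, and put $R=\omega_\sigma^k\wedge\omega^{n-k-1}$. From
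\[
\int\chi^2d\sigma\wedge d^c\sigma\wedge R
\le\int\chi^2\sigma\,\omega\wedge R
-2\int\chi\sigma\,d\chi\wedge d^c\sigma\wedge R
\]
and the Cauchy--Schwarz inequality, the left side stays bounded as
$\chi\uparrow1$. Hence
$\int\chi^2dd^c\sigma\wedge R=-2\int\chi\,d\chi\wedge d^c\sigma\wedge R\to0$,
which is the claim for $k+1$.

Choose a continuous function $1/4\le F\le\Lambda$ on $M$, equal to
$\Lambda$ outside a compact set $K_M$, with
$\int F\omega^n\le\frac12\Vol M$. For $\eps>0$, the equation
\[
\omega_\sigma^n=\exp(\eps\sigma)F\omega^n
\]
has the constant subsolution $-\eps^{-1}\log\Lambda$ and the constant
supersolution $\eps^{-1}\log4$. The Perron method gives an $\omega$-PSH
solution $\sigma_\eps$ between them. Its total mass is $\Vol M$, so
$b_\eps=\sup\sigma_\eps$ is positive.

Outside $K_M$ we have $\omega_{\sigma_\eps}^n\ge\omega^n$, so
$\sigma_\eps$ is subharmonic there by (P3). Thus
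$\max(\sigma_\eps,\sup_{K_M}\sigma_\eps+1)$ is bounded and subharmonic on
$M$, hence constant. This gives $\sup_{K_M}(\sigma_\eps-b_\eps)\ge-1$.
Along a sequence $\eps\to0$, the PSH functions
$\psi_\eps=\varphi+\sigma_\eps-b_\eps\le\varphi$ on $D$ therefore converge
in $L^1_{\rm loc}$ and almost everywhere to a PSH function $\psi$.

Since $b_\eps>0$, we have
$\MA(\psi_\eps)\ge\exp(\eps(\psi_\eps-\varphi))F\omega^n$. By the
concavity of $\det^{1/n}$, in the form \cite[Theorem 5.7]{BT76}, the
inequality \eqref{detpsi} holds for $\psi_\eps$ with
$\exp(\eps(\psi_\eps-\varphi))F$ in place of $F$. Let $\eps\to0$, and take
$K$ whose image contains $K_M$.
\end{proof}

\subsection{The symmetric factor}
Let
\[
\cW=\{Y:\ u_Y=0,\ u_{iY}\ge0\},\qquad\fh=\cW-\cW.
\]
The convex cone $\cW$ consists of complete holomorphic fields and is
$\Aut(D)$-invariant. So $\fh$ is an ideal in the Lie algebra of $\Aut(D)$.
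The next statement is the part of the Nadel--Frankel splitting theorem
\cite{N90,F95} that we need in finite volume. As in \cite{N90}, the proof
combines the Einstein condition with invariant theory.

\begin{proposition}\label{split}
There is a biholomorphism $D\simeq D_1\times D_2$, where $D_1$ is a
bounded symmetric domain or a point, such that $\omega$ is a product
metric, every automorphism is a product map, and every field in $\cW$ is
tangent to $D_1$.
\end{proposition}
\begin{proof}
\emph{Step 1. Let $P\in\fh^{\otimes k}$, $k\ge1$, span a line preserved by
a finite index subgroup $\Gamma'\le\Gamma$. Then $P$ induces the zero
section of $TD^{\otimes k}$.}

Define norms on $\fh$ by
\[
\|Y\|_z=\inf\{u_{iY'}(z)+u_{iY''}(z):\ Y=Y'-Y'',\ Y',Y''\in\cW\},
\]
and give $\fh^{\otimes k}$ the projective tensor norms. Suppose that the
section is nonzero. By \eqref{harnack}, $b(z)=\log\|P\|_z$ is Lipschitz
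for $\omega$, and $h=\log|P|_\omega-b$ is bounded above. Both $h$ and
$\nabla b$ descend to $\Gamma'\backslash D$. Since
$\operatorname{Ric}\omega=-\omega$, the Bochner formula gives
$\Delta\log|P|_\omega\ge k/2$ where $P\ne0$. For $\eps,\theta>0$, put
$\beta=(\exp(\eps h)-\theta)_+$. Integrating by parts on
$\Gamma'\backslash D$ and absorbing the terms with $\nabla h$, we obtain
\begin{align*}
c\int\chi^2\beta^2
&\le-\int\langle\nabla(\chi^2\beta^2),\nabla h+\nabla b\rangle\\
&\le C\eps\int\exp(2\eps h)+C_\eps\int(|\nabla\chi|+|\nabla\chi|^2).
\end{align*}
Letting $\chi\uparrow1$ and $\theta\to0$ gives $c\le C\eps$, which is
false for small $\eps$.

\emph{Step 2. The algebra $\fh$ is semisimple.} Otherwise it has a nonzero
abelian ideal $\mathfrak a$ preserved by all its automorphisms. Let
$Y_1,\dots,Y_k$ be a basis of $\mathfrak a$. The closure of
$\exp\mathfrak a$ is abelian and acts properly and effectively, so its
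principal isotropy group is trivial. Thus the $Y_j$ are linearly
independent over $\mathbb R$ at some point. As the $f_{Y_j}$ are
imaginary,
\[
0=f_{[Y_j,Y_l]}=Y_jf_{Y_l}-Y_lf_{Y_j}
=\langle Y_l,Y_j\rangle_\omega-\langle Y_j,Y_l\rangle_\omega.
\]
Their Hermitian Gram matrix is real, so they are independent over $\C$ at
that point. Then $P=Y_1\wedge\dots\wedge Y_k$ contradicts Step 1.

\emph{Step 3. The orbits.} Let $H$ be the connected subgroup with Lie
algebra $\fh$, and let $\fq=\fq_z=\{Y\in\fh_\C:Y(z)=0\}$. A finite index
subgroup of $\Gamma$ acts on $\fh$ by inner automorphisms. By Step 1, all
homogeneous invariant polynomials of positive degree vanish on
$\fq^\perp$, the orthogonal of $\fq$ for the Killing form. So $\fq^\perp$
consists of nilpotent elements. In particular it is isotropic, hence an
ideal of $\fq$. It therefore lies in the nilradical of a Borel subalgebra,
and $\fq$ is parabolic.

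The isotropy algebra $\fh\cap\fq$ is compactly embedded. Its
complexification $\fq\cap\bar\fq$ is an intersection of two parabolic
subalgebras, so it has full rank. Thus $\fh\cap\fq$ contains a compact
Cartan subalgebra $\mathfrak t$ of $\fh$. Conjugation exchanges opposite
root spaces of $\mathfrak t$, and $\fq$ contains at least one of each
pair. Hence every subalgebra of $\fh$ containing $\mathfrak t$ has a
complex orbit through $z$.

Apply this to a maximal compactly embedded subalgebra
$\fk\supset\fh\cap\fq$. Its center lies in $\mathfrak t$, so its orbit is
a compact complex submanifold of $D$, that is, a point. Thus
$\fh\cap\fq=\fk$. The normalizer of $\fk$ in $H$ is $\exp\fk$, so this
group is the stabilizer of both $z$ and $\fq_z$. The orbit $Hz$ is a
symmetric space of noncompact type with an invariant complex structure,
hence a bounded symmetric domain.

\emph{Step 4. The product.} The subspaces $\fq_z$ have constant dimension,
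so $\pi(z)=\fq_z$ is an $H$-equivariant holomorphic map into a flag
manifold. It maps each orbit biholomorphically onto an open orbit, and by
connectedness its image is a single orbit $D_1$. Let $D_2=\pi^{-1}(o)$ for
some $o\in D_1$. The map $(ho,z)\mapsto hz$, $h\in H$, is a smooth,
separately holomorphic bijection $D_1\times D_2\to D$, hence a
biholomorphism. Automorphisms normalize $H$, so they preserve both
foliations. The form $\omega^n$ is $H$-invariant, so it is a product, and
then so is its Ricci form $-\omega$.
\end{proof}

\section{The proofs of main theorems}\label{sec3}

We begin with two propositions needed for Theorem~\ref{field}. Call
$v\in\cE$ \emph{admissible} if $v\ge\max(C\rho,-1)$ for some $C$, and
$\MA(v)$ is carried by $\{v\le-s_0\}$ for some $s_0>0$. We then write
\[
m=\int_D\MA(v)>0,\qquad\Omega_s=\{v<-s\},\qquad\mu_s=\MA(\max(v,-s)).
\]
For $0<s<s_0$, the measure $\mu_s$ has mass $m$ and is carried by
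$\{v=-s\}$. For a PSH function $W\not\equiv-\infty$, integration by parts
gives the Lelong--Jensen formula (cf.\ \cite{De87})
\begin{equation}\label{jensen}
\Theta_W(s):=\int W\,d\mu_s
=\int W\MA(v)+\int(-v-s)_+\,dd^cW\wedge(dd^cv)^{n-1}.
\end{equation}
So $\Theta_W$ is finite, convex and nonincreasing on $(0,s_0)$.

The first proposition prevents escape of mass. The use of a large volume
form in (a) goes back to Carlson and Griffiths \cite{CG72}, and the use of
convexity along sublevel sets in (b) is in the spirit of Berndtsson and
Lempert \cite{BL16}.

\begin{proposition}\label{tight}
There are constants $A,B$, depending only on $n$ and $\eta$, with the
following property. Let $F$ be as in Lemma~\ref{CY} and let $v$ be
admissible. Then both statements below hold along some sequence $s\to0$.
\begin{enumerate}
\item[(a)] If $-1\le w\le0$ is PSH on $D$ and $\MA(w)=f\omega^n$, then
\[
\int_{\Omega_{s/32}}F^{1/n}f^{1-1/n}\omega^n\le Bms^{-n}.
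\]
\item[(b)] There is a PSH function $U$ on $D$ with
\[
\max(2v/s,-1)\le U\le0,\quad\MA(U)\le A\omega^n,\quad
\mu_s\{U\ge-\tfrac12\}\le4^{-n-1}m.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $N\ge128$ with $2(3C_0\log N+2)/N\le4^{-n-1}$, and let $\psi$ be given
by Lemma~\ref{CY}. By \eqref{growth},
$\Theta_\varphi(s)+\Theta_\psi(s)\le2C_0m\log(1/s)+O(1)$. Hence infinitely
many $s=N^{-k}$ satisfy
\begin{equation}\label{good}
\Theta_W(s/N)-\Theta_W(s)\le3C_0m\log N\qquad\text{for }W=\varphi,\psi.
\end{equation}
We use the small ones among these.

(a) Put $h=(-v-s/64)_+$. We have $dd^ch^k\ge-kh^{k-1}dd^cv$ for $k\ge2$,
and $dd^ch\ge-\mathbf 1_{\{v\le-s/64\}}dd^cv$. Integrating by parts $n-1$
times, as in \cite{Bl93}, and using \eqref{jensen}, we get
\begin{align*}
\int h^{n-1}dd^c\psi^e\wedge(dd^cw)^{n-1}
&\le(n-1)!\int_{\{v\le-s/64\}}dd^c\psi^e\wedge(dd^cv)^{n-1}\\
&\le\frac{128\,(n-1)!}{s}
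\big(\Theta_{\psi^e}(s/128)-\Theta_{\psi^e}(s/64)\big).
\end{align*}
On $\Omega_{s/32}$ we have $h\ge s/64$. Bound the left side from below by
(P3) and \eqref{detpsi}, let $e\to0$, and apply \eqref{good}.

(b) Put $\varphi_a=\varphi_{\Omega_a}$, so that $\varphi_a=\varphi$ for
$a\le0$. By Theorem~\ref{variation}, $\varphi_{\Real a}(z)$ is PSH on the
pseudoconvex domain $\{v(z)+\Real a<0\}$. Let $\lambda=N/s$. Kiselman's
minimum principle \cite{Ki78} shows that
\[
\Psi(z)=\inf_{a<|v(z)|}\big(\varphi_a(z)-\lambda a\big)
\]
is PSH on $D$. Set
\[
V=\Psi-\varphi-\lambda v
=\inf_{a<|v|}\big(\varphi_a-\varphi+\lambda(|v|-a)\big).
\]
Then $0\le V\le\lambda|v|$, and $V/\lambda\to0$ pointwise as
$\lambda\to\infty$. The function
\[
I(r)=\int(\varphi+V)\,d\mu_r=\Theta_\Psi(r)+\lambda mr
\]
is nonnegative and convex. By dominated convergence,
$I(s_0/2)=o(\lambda)=o(1/s)$. Since $V\le1$ on $\{v=-s/N\}$, convexity
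gives
\[
I(s)\le I(s/N)+\frac{2s}{s_0}I(s_0/2)\le\Theta_\varphi(s/N)+2m
\]
for small $s$. By \eqref{good}, $\int V\,d\mu_s\le(3C_0\log N+2)m$. So
$V<N/2$ outside a set of $\mu_s$-measure at most $4^{-n-1}m$. At a point
with $v=-s$ and $V<N/2$, some $a>s/2$ satisfies $\varphi_a-\varphi<N/2$.
At such a point,
\begin{equation}\label{fat}
\varphi_{s/2}-\varphi<N/2.
\end{equation}

Let $A=\exp N$. By \cite{CK06}, the equation
\[
\MA(U)=A\,(1+U)_+\mathbf 1_{\Omega_{s/2}}\,\omega^n,
\]
whose right side is continuous and nondecreasing in $U$ and has bounded
mass, has a negative PSH solution with zero boundary values in Cegrell's
sense. The measure $\MA(U)$ vanishes on $\{U<\max(2v/s,-1)\}$, so this set
is empty by the domination principle. On $\Omega_{s/2}$,
\[
\MA(\varphi+N(1+U))\ge\big(1+A(1+U)\big)\omega^n\ge\exp(N(1+U))\,\omega^n.
\]
Thus $\varphi+N(1+U)$ is a subsolution of the K\"ahler--Einstein equation,
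and $N(1+U)\le\varphi_{s/2}-\varphi$. So $U<-1/2$ wherever \eqref{fat}
holds.
\end{proof}

Now let $X$ be sectorial. The set of $\zeta$ such that $\zeta X$ is
semicomplete is a convex cone. It is closed by Lemma~\ref{limit}, and it
is not $\C$ by Liouville's theorem. After multiplying $X$ by a constant,
we may assume that for some $\alpha$
\begin{equation}\label{edge}
\zeta X\text{ is semicomplete if }\zeta\in S,
\text{ and is not if }\operatorname{Im}\zeta<0.
\end{equation}
This is preserved by positive multiples. Until the end of the proof of
Proposition~\ref{flat}, constants $C,c$ depend only on $n$ and $\alpha$.

Put $\delta=\delta_X$ and $a=\log(2/\kappa)$. Following Demailly's use of
translated distance functions \cite{De87}, consider the PSH functions
\[
q_r=\log(\kappa r)-\log(\delta\circ\Phi_{r\xi}),\qquad r>0.
\]
By \eqref{delta}, $q_r\le0$ on $D$, $q_r\ge-a$ on $\{\delta\le r\}$, and
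$q_r<-a-1$ on $\{\delta\ge6r\}$.

\begin{lemma}\label{local}
If $L\subset\{\delta\ge6r\}$ is compact, then
$\cp L\le C\cp\Phi_{r\xi}(L)$.
\end{lemma}
\begin{proof}
Let $-1\le w\le0$ be PSH. Define
$\tilde w=\max(w\circ\Phi_{r\xi}^{-1}-a,q_r)$ on $\Phi_{r\xi}(D)$, and
$\tilde w=q_r$ elsewhere. Outside $\Phi_{r\xi}(D)$ we have $\delta\le r$,
so $q_r\ge-a$. Thus $\tilde w$ is PSH, with values in $[-a-1,0]$. It
equals $w\circ\Phi_{r\xi}^{-1}-a$ near $\Phi_{r\xi}(L)$. Hence
$\MA(w)(L)\le(a+1)^n\cp\Phi_{r\xi}(L)$.
\end{proof}

The second proposition produces a function $v$ whose level set
$\{v=-s\}$ is hardly changed by $X$ in time $cs$, although most of it has
$\delta\ll s$.

\begin{proposition}\label{flat}
Assume \eqref{edge}. There is $C_1=C_1(n,\alpha)$ such that, for every
small $\eps>0$, after replacing $X$ by a positive multiple, some
admissible $v$ satisfies the following for all $s>0$:
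\begin{enumerate}
\item[(i)] $v\circ\Phi_\zeta\le v+C_1|\zeta|$ for $\zeta\in S$;
\item[(ii)] $\cp(\Omega_s\cap\{v\circ\Phi_t\le2v\})\le C_1tms^{-n-1}$ for
$0<t<t_0(v)$;
\item[(iii)] $\cp(\Omega_s\cap\{\delta>\eps s\})\le\eps ms^{-n}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\tau>0$ be small. It will be fixed in terms of $\eps$ in Step 4. For
an interval $I$, write $\Phi_I(L)=\bigcup_{x\in I}\Phi_x(L)$.

\emph{Step 1. After rescaling $X$, there is a compact set $E_0$ of
positive measure such that $E=\Phi_{[0,1]}(E_0)$ satisfies}
\begin{equation}\label{box}
\delta\le\tau\text{ on }E,\qquad\cp E\le6\cp\Phi_{[1/3,2/3]}(E_0).
\end{equation}

There are $z$ and $T>0$ with $\delta(\Phi_Tz)<\tau^2T$. Otherwise every
integral curve would extend to the union of the discs
$\{|\zeta-T|<\tau^2T\}$, contrary to \eqref{edge}. Rescale so that $T=1$.
Since $-\log\delta\circ\Phi_1$ is PSH, the nonempty set
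$\{\delta\circ\Phi_1<\tau^2\}$ contains a compact set of positive measure.
Let $L$ be its image under $\Phi_{\tau^2\xi}$. By \eqref{delta},
$\kappa\tau^2\le\delta\le2\tau^2$ on $\Phi_{[0,1]}(L)$.

The numbers $c_j=\cp\Phi_{[j\tau,(j+1)\tau]}(L)$ are positive and
nonincreasing. Apply Lemma~\ref{local} repeatedly to $\Phi_{[0,\tau]}(L)$,
each time with $r$ equal to one sixth of the current lower bound for
$\delta$. This bound is multiplied by $1+\kappa/6$ at each step. After
$O(|\log\tau|)$ steps, the total shift is $R\xi$ with $R\ge2$. Since
$R\xi-x\in S$ for $0\le x\le1$, we get $c_j\ge\tau^Cc_0$ for $j\tau\le1$.
As $\tau$ is small, some $j$ with $(j+3)\tau\le1$ has $c_{j+1}\ge c_j/2$.
Take $E_0=\Phi_{j\tau}(L)$ and replace $X$ by $3\tau X$. Then
$\cp E\le3c_j\le6c_{j+1}$, and \eqref{box} follows.

\emph{Step 2. The function $v$, and (i).} Fix once and for all
$g\in C_c^\infty(0,1)$ with $-1\le g\le0$ and $g=-1$ on $[1/3,2/3]$. Let
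$v$ be the regularized supremum of all negative PSH functions $w$ with
\[
w(\Phi_xz)\le g(x)\qquad(z\in E_0,\ 0\le x\le1).
\]
Then $-1\le v<0$, and $v$ dominates a multiple of $\rho$. It satisfies the
constraints outside a pluripolar set. The obstacle is lower
semicontinuous, so by balayage $\MA(v)$ is carried by the points
$\Phi_xz\in E$ with $v(\Phi_xz)=g(x)$. Hence $v$ is admissible.

Since $v$ lies below the relative extremal function of
$\Phi_{[1/3,2/3]}(E_0)$, (P2) and \eqref{box} give $\cp E\le6m$. Testing
$\cp E$ with $\max(v/2\theta,-1)$ gives
\begin{equation}\label{shallow}
\MA(v)\{v\ge-\theta\}\le6(2\theta)^nm\qquad(\theta>0).
\end{equation}

Let $\hat g$ be the bounded harmonic function on the sector $S$ with
boundary values $g$ on $[0,1]$ and $0$ elsewhere. It is $C$-Lipschitz. For
a competitor $w$ and $z\in E_0$, the maximum principle gives
$w(\Phi_\zeta z)\le\hat g(\zeta)$. So $w\circ\Phi_\zeta-C|\zeta|$ is again
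a competitor, which proves (i).

\emph{Step 3. Proof of (ii).} With $C$ as in Step 2, put
\[
v_1=v\circ\Phi_t-Ct,\qquad v_2=\max\big(v_1,(1+\tfrac1{2n})v\big),\qquad
h=v-v_2.
\]
Then $v_2\in\cE$ and $0\le h\le|v|/2n$. For small $t$, the measure
$\MA(v_1)=\Phi_t^*\MA(v)$ has mass $m$ and is carried by points
$\Phi_{x-t}z\in E$ with $v(\Phi_xz)=g(x)$. At these points, outside a
pluripolar set, $v\le g(x-t)\le v_1+2Ct$. As $\sup_Ev<0$, for small $t$ we
also have $v_1>(1+\frac1{2n})v$ there. By (P1), $\nu=\MA(v_2)-\MA(v_1)$ is
a positive measure, and
\begin{equation}\label{E1}
\mathcal I:=\int h\MA(v_2)\le2Ctm+\frac1{2n}\int|v|\,d\nu.
\end{equation}
The integrals $\int h\,(dd^cv_2)^j\wedge(dd^cv)^{n-j}$ increase with $j$,
since consecutive differences are integrals of $dh\wedge d^ch$ against
positive currents. Thus
\[
\int|v|\,(\MA(v_2)-\MA(v))
=\sum_{j=0}^{n-1}\int h\,(dd^cv_2)^j\wedge(dd^cv)^{n-j}\le n\mathcal I.
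\]
Also $\int|v|\MA(v_1)\ge\int|v_1|\MA(v_1)-2Ctm\ge\int|v|\MA(v)-2Ctm$.
Hence $\int|v|\,d\nu\le n\mathcal I+2Ctm$, and \eqref{E1} yields
$\mathcal I\le6Ctm$. On the set in (ii) we have $h=|v|/2n>s/2n$. By (P2),
its capacity is at most $(4n/s)^{n+1}\mathcal I$.

\emph{Step 4. Proof of (iii).} We compare, by Lemma~\ref{futaki}, a
function whose derivative along $X$ is large on most of its
Monge--Amp\`ere mass with one whose derivative is small on $\Omega_{s/2}$.

Let $L$ be a finite union of closed balls in the open set
$\Omega_s\cap\{\delta>\eps s\}$. It suffices to bound $\cp L$. Put
$r=\eps s/6$ and
\[
L'=\bigcup_{|\zeta|\le\kappa r/8}\Phi_{r\xi/2+\zeta}(L).
\]
By (i), $L'\subset\Omega_{s/2}$, as $\eps$ is small. Let $Z_0$ be the
relative extremal function of $\Phi_{r\xi/2}(L')$. It equals $-1$ on this
set, which is a union of biholomorphic images of closed balls. Define the
PSH function
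\[
Z=\sup_{|\zeta|\le\kappa r/4}
\Big(Z_0\circ\Phi_{r\xi/2+\zeta}-\frac{16|\zeta|}{\kappa r}\Big).
\]
Then $-1\le Z\le0$. The supremum is attained with $|\zeta|\le\kappa r/16$,
so $Z$ is Lipschitz along the complex flow and $|XZ|\le C/r$.

For $z\in L$, the function $Z_0(\Phi_{r\xi+\zeta}z)$ is negative and
subharmonic for $|\zeta|<\kappa r$, and equals $-1$ for
$|\zeta|\le\kappa r/8$. It is thus at most
$-1+\log^+(8|\zeta|/\kappa r)$. It follows that
$Z=-1=Z_0\circ\Phi_{r\xi/2}$ on $L'$, while $Z\ge Z_0\circ\Phi_{r\xi/2}$
everywhere. By (P1) and Lemma~\ref{local},
\begin{equation}\label{massZ}
\MA(Z)(\Omega_{s/2})\ge\cp\Phi_{r\xi/2}(L')\ge\cp\Phi_{r\xi}(L)\ge c\cp L.
\end{equation}

Let $q=\max(q_\tau,-a-2)$. Along the flow of $\xi X$, the function
$\delta$ grows at rate at least $\kappa$, so $q_\tau$ decreases at rate at
least $\exp(q_\tau)/\tau$. Put $Y=-c'\eps\,\xi X$ with $c'=c'(n,\alpha)$
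small. Using also (i), we have, as distributions,
\begin{equation}\label{deriv}
\Real Yv\ge-\frac18,\qquad|Y(sZ)|\le1,\qquad
\Real Yq\ge\frac{c\eps}{\tau}(q+a+2)\ge0.
\end{equation}
Let $0<\theta<1$. Let $\max_e$ be the regularized maximum, which equals
$\max$ when its arguments differ by at least $e$. Define
\[
w_0=v^e+\theta\max\nolimits_e\Big(\frac{\theta q^e}{a+3},v^e\Big),\qquad
w_1=\max\nolimits_e\Big(w_0,\frac s4(Z^e-1)\Big).
\]
Fix an open set $D_0\Subset D$ containing the closures of $\Omega_\theta$
and $\Omega_{s/16}$. For small $e$, these functions are smooth and PSH
near $\overline{D_0}$, and they agree near $\partial D_0$, where
$w_0\ge2v\ge-s/8$. The gradient of $\max_e$ is a convex combination of the
gradients of its arguments. So \eqref{deriv} and Lemma~\ref{futaki}(2)
give $\Real Yw_i\ge-1/2$ on $\overline{D_0}$. Hence $1/(1+Yw_i)$ has
positive real part and modulus at most $2$. Let $\mathcal J_e$ be the
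common value of the two integrals in Lemma~\ref{futaki}(1).

On a given compact subset of $\Omega_{s/2}$, for small $e$ we have
$w_1=\frac s4(Z^e-1)$ and $|Yw_1|\le1/2$. By \eqref{massZ},
\[
\liminf_{e\to0}\Real\mathcal J_e\ge cs^n\cp L.
\]
On a given compact subset of $\Omega_\theta$, for small $e$ we have
$w_0=v^e+\theta^2q^e/(a+3)$. Since $q^e\ge q$, at the points of this
subset where $q>-a-1$ we get $|1+Yw_0|\ge c\eps\theta^2/\tau$. The set
$O=\Omega_\theta\cap\{q>-a-1\}$ is plurifine open. As $q\ge-a$ on $E$,
\eqref{shallow} gives $\MA(v)(O)\ge(1-C\theta)m$. Moreover
$\MA(w_0)\ge\MA(v^e)$. As $e\to0$, $w_0$ decreases to a function between
$(1+\theta)v$ and $v$, whose total mass is at most $(1+\theta)^nm$. By
(P1),
\[
\limsup_{e\to0}|\mathcal J_e|\le C\Big(\theta+\frac{\tau}{\eps\theta^2}\Big)m.
\]
Thus $\cp L\le C(\theta+\tau\eps^{-1}\theta^{-2})ms^{-n}$. Choosing first
$\theta$ and then $\tau$ small in terms of $\eps$, $n$ and $\alpha$ proves
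(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{field}]
Normalize $X$ by \eqref{edge}. Let $A,B$ be as in
Proposition~\ref{tight}, put $c_0=16^{-n-1}$, and choose $\Lambda>1$ with
$(A/\Lambda)^{1/n}B\le c_0/4$. Let $K$ and $F$ be given by Lemma~\ref{CY}.
We claim that
\begin{equation}\label{claim}
\inf_{\Gamma K\cap\{\delta_X<\infty\}}u_X\delta_X=0.
\end{equation}
The product $u_X\delta_X$ is unchanged when $X$ is multiplied by a
positive number. So, given a small $\eps>0$, we may take $X$ and $v$ from
Proposition~\ref{flat}. Take a small $s$ and a function $U$ from
Proposition~\ref{tight}. Set
\[
Q=ms^{-n},\qquad t=16^{-2n-3}s/C_1,\qquad
\nu=\MA(U\circ\Phi_t)|_{\Omega_{s/16}}.
\]

We first show that $\nu$ has mass at least $c_0Q$. Let
$G=\{v\circ\Phi_t>2v\}$. By (ii),
$\cp(\Omega_{s/16}\setminus G)\le16^{-n-2}Q$. The functions
\[
w_1=\max(v\circ\Phi_t/s,\,-1,\,2v/s),\qquad w_2=\max(U\circ\Phi_t,\,4v/s)
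\]
belong to $\cE$ and take values in $[-1,0]$. On the plurifine open set $G$
we have $\MA(w_1)=s^{-n}\Phi_t^*\mu_s$ and $w_2=U\circ\Phi_t$. By (i),
$w_1<-3/4$ on $\{v\le-s\}$, a set of capacity at least $Q$. So (P2) gives
\[
\MA(w_1)\{w_1<-1/2\}\ge4^{-n}Q.
\]
The set $\{w_1<-1/2\}$ lies in $\Omega_{s/4}$. Removing from it the
complement of $G$ and the set $\{U\circ\Phi_t\ge-1/2\}$, we obtain
\[
\cp\{w_2<-1/2\}\ge(4^{-n}-16^{-n-2}-4^{-n-1})Q\ge4^{-n}Q/2.
\]
By (P2) again, $\MA(w_2)$ has mass at least $16^{-n}Q/2$ on
$\{w_2<-1/4\}\subset\Omega_{s/16}$. Removing the complement of $G$ once
more gives $\nu(D)\ge c_0Q$.

The density of $\nu$ with respect to $\omega^n$ is at most $AJ_t$. Since
$F\ge1/4$, Proposition~\ref{tight}(a) gives
$\int J_t^{-1/n}d\nu\le(4A)^{1/n}BQ$. By \eqref{jac} and the inequality
$-\log J_t\le nJ_t^{-1/n}$, there is $t'\in[0,t]$ such that
$\nu'=(\Phi_{t'})_*\nu$ satisfies
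\[
\int u_X\,d\nu'\le C_2Q/s,\qquad C_2=C_2(n,\eta,\alpha).
\]
By (i), $\nu'$ is carried by $\Omega_{s/32}$. Moreover
$\nu'\le\MA(U\circ\Phi_{t-t'})\le A\omega^n$. Therefore
Proposition~\ref{tight}(a), Proposition~\ref{flat}(iii) and Markov's
inequality give
\[
\nu'(D\setminus\Gamma K)\le\frac{c_0Q}4,\qquad
\nu'\{\delta>\eps s\}\le\eps Q,\qquad
\nu'\Big\{u_X>\frac{4C_2}{c_0s}\Big\}\le\frac{c_0Q}4.
\]
If $\eps\le c_0/4$, some point avoids these three sets. It lies in
$\Gamma K$ and has $u_X\delta_X\le4C_2\eps/c_0$. This proves
\eqref{claim}.

Choose $z_j=\gamma_jk_j$ with $k_j\in K$, $k_j\to k$ and
$(u_X\delta_X)(z_j)\to0$. Put $Y_j=\gamma_j^*X/u_{\xi X}(z_j)$, so that
$u_{\xi Y_j}(k_j)=1$. By \eqref{harnack} and \eqref{size}, a subsequence
converges locally uniformly to a field $Y$, and $u_{Y_j}(k_j)\to0$. Then
$u_Y\ge0$ vanishes at $k$, so $u_Y=0$ and $Y$ is complete. Finally
$\kappa u_{iY}=u_{\xi Y}$ is nonnegative and equals $1$ at $k$. Hence
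$u_{iY}>0$ and $Y\in\cW\setminus\{0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Harrington's theorem \cite{Ha08}, a bounded pseudoconvex Lipschitz
domain has a PSH function $\rho$ with
$cd_D^\eta\le-\rho\le Cd_D^\eta$ for some $\eta>0$. So all the preceding
results apply. Write $D\simeq D_1\times D_2$ as in
Proposition~\ref{split}, and suppose that $n_2=\dim D_2>0$. We construct a
sectorial field tangent to $D_2$. Theorem~\ref{field} then gives a nonzero
field in $\cW$ tangent to $D_2$, which is a contradiction.

Let $p\in\overline D$ have maximal norm, and put
$P(z)=\Real\langle p-z,p\rangle\ge|z-p|^2/2$. The function
$\sup_{\gamma\in\Gamma}(-P\circ\gamma)$ is continuous, bounded, invariant
and PSH. It is thus constant, equal to $0$. So some sequence in $\Gamma$
converges to $p$ at one point, hence locally uniformly by Harnack's
inequality. This is the argument of \cite[Proposition 2.7]{PW2}.

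Since $\partial D$ is Lipschitz, there are a constant field $X\ne0$ and a
sector $S$ such that, for all $z\in D$ near $p$ and all small
$\zeta\in S$,
\begin{equation}\label{cone}
z+\zeta X\in D,\qquad\delta_X(z)\le Cd_D(z).
\end{equation}
We will rescale $X$ at points where its $D_2$ component does not vanish in
the limit. We find these points with the heat flow.

\emph{Step 1. Choice of the points.} Let $H_t$ be the heat semigroup of
$\Delta$, and $H'_t$ that of the Laplacian $\Delta'$ of $D_2$, acting on
the second variable. Both metrics are complete with Ricci curvature
bounded below. So both semigroups preserve mass, nonnegative solutions of
the heat equation are determined by their initial values, and the mean
displacement at time $T\ge1$ is $O(T)$ \cite{LY86}. In particular
$H'_tP=P$ and $H'_t\varphi=\varphi+n_2t$.

Put $\ell=-\log H_1|\rho|$. Since $|\rho|$ is superharmonic, $H_t|\rho|$
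is nonincreasing in $t$. Thus $\ell\ge-\log|\rho|$, and the Li--Yau
inequality $|\nabla\log h|^2\le C+C\partial_t\log h$, applied to
$h=H_t|\rho|$ at $t=1$, shows that $\ell$ is Lipschitz for $\omega$. Hence
\[
G_T:=H'_T\ell-\ell\le C_3T\quad(T\ge1),\qquad\ell\ge\varphi/C_0-C.
\]

Fix a ball $B_0\Subset D$ that embeds in $M$, and put $c_1=1/(3C_0)$. For
$\gamma\in\Gamma$, let $\nu_0$ be the normalized volume on $\gamma B_0$,
and let $\nu_t$ be its evolution under $H'_t$. Since $H'_t$ commutes with
$\Gamma$, the image of $\nu_t$ in $M$ has density at most $1/\Vol B_0$. So
there is a compact set $K\subset D$, independent of $\gamma$ and $t$, with
$\nu_t(D\setminus\Gamma K)\le c_1/(2C_3)$.

Fix $T\ge1$. As $N\to\infty$,
\[
\sum_{l=0}^{N-1}\int G_T\,d\nu_{lT}=\int\ell\,d\nu_{NT}-\int\ell\,d\nu_0
\ge3c_1NT-O(1).
\]
So some $l$ has $\int G_T\,d\nu_{lT}\ge2c_1T$, and then
$\nu_{lT}\{G_T\ge c_1T\}\ge c_1/C_3$. Also
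$\int P\,d\nu_{lT}=\int P\,d\nu_0$, which is arbitrarily small for
suitable $\gamma$. We conclude that there are $\gamma_j\in\Gamma$ and
$k_j\to k$ in $K$ with
\[
\gamma_jk_j\to p,\qquad G_T(\gamma_jk_j)\ge c_1T.
\]
As before, $\gamma_j\to p$ locally uniformly.

\emph{Step 2. The limit field.} Let $Y_j=t_j\gamma_j^*X$, with $t_j>0$
chosen so that the Euclidean norm satisfies $\sup_{B_0}|Y_j|=1$. Then
$\delta_{Y_j}\ge c$ at the center of $B_0$. By \eqref{cone}, on each
compact set and for large $j$,
\begin{equation}\label{scale}
t_j\delta_{Y_j}=\delta_X\circ\gamma_j\le Cd_D\circ\gamma_j.
\end{equation}
Hence $t_j\to0$. By \eqref{cone} and Lemma~\ref{limit}(1), a subsequence
of $Y_j$ converges to a nonzero field $Y$ such that $\zeta Y$ is
semicomplete for $\zeta\in S$. Put $u=u_{\xi Y}$.

The constants below do not depend on $T$. Cauchy's estimate on $B_0$ and
\eqref{harnack} give $u(k)\le C$. Consider the uniformly Lipschitz
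functions $\ell_j=\ell\circ\gamma_j+\eta\log t_j$. Cauchy's estimate for
$\gamma_j^{-1}$ gives $|Y_j|\le Ct_j/(d_D\circ\gamma_j)$, so
$\ell_j\ge\eta\log|Y_j|-C$. Thus $\ell_j\ge-C$ somewhere on
$\overline{B_0}$, and therefore $\ell_j(k_j)\ge-C$.

On the other hand, \eqref{scale} and \eqref{size} give
\[
\liminf_jt_j^{-\eta}|\rho|\circ\gamma_j\ge c\,\delta_Y^\eta\ge cu^{-\eta}.
\]
By Jensen's inequality, $H_1(u^{-\eta})\ge(H_1u)^{-\eta}\ge cu^{-\eta}$.
So Fatou's lemma gives $\limsup\ell_j\le\eta\log u+C$. A subsequence of
$\ell_j$ thus converges locally uniformly, and dominated convergence yields
\begin{equation}\label{drift}
c_1T\le\lim_j\big(H'_T\ell_j-\ell_j\big)(k_j)\le\eta\,(H'_T\log u)(k)+C.
\end{equation}

If $Y$ is tangent to $D_1$, then $f_Y$ is holomorphic along $D_2$, so
$\Delta'u=0$ and $(H'_T\log u)(k)\le\log u(k)\le C$. For large $T$ this
contradicts \eqref{drift}. Fix such a $T$. Then the $D_2$ component
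$Y^{(2)}(o,\cdot)$ of $Y$ is nonzero for some $o\in D_1$. Let $\Phi$ be
the flow of $Y$. For $\zeta\in S$, apply Lemma~\ref{limit}(2) to the
self-maps
\[
(z_1,z_2)\longmapsto\big(z_1,\operatorname{pr}_2\Phi_{t\zeta}(o,z_2)\big).
\]
It shows that $(0,Y^{(2)}(o,z_2))$ is a sectorial field tangent to $D_2$,
as required. Hence $D_2$ is a point and $D\simeq D_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The Ahlfors--Schwarz lemma for volume forms, applied to maps $\B^n\to D$,
bounds $\omega^n$ by a constant multiple of the Kobayashi--Eisenman volume
form. If $\Gamma\backslash D$ is quasi-projective, choose a smooth
compactification with normal crossing boundary. On each punctured polydisc
at infinity, the same lemma bounds $\omega^n$ by a multiple of the
Poincar\'e volume form, which is integrable near the boundary divisor. In
both cases the K\"ahler--Einstein volume is finite, and
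Theorem~\ref{main} applies.
\end{proof}

\end{document}
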